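\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\title{Reed--Muller Codes of Constant Codegree\\ Achieve Capacity for Random Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A long-standing question in coding theory is whether Reed--Muller codes correct as many random errors as Shannon's counting bound allows. At constant rate the answer is now known to be yes. At high rate, where the question was posed by Abbe, Shpilka and Wigderson (2015), the known guarantees are only about the square root of the counting bound.

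We settle the question for the codes $\RM(n-d-1,n)$, whose parity checks are the polynomials of degree at most $d$, for every fixed $d\ge3$. We prove that they correct $(1-o(1))n^{d-1}/d!$ random errors, which is optimal including the constant. In the language of tensors, a random sum of $d$th powers over $\F_2$ determines its summands up to the parameter count. As an application we find the typical distance of a word from the code, and we determine the covering radius within a factor $2+o(1)$, where the previous factor was $d$.

The proof shows that a parameter count is essentially tight, as Derksen, Makam and Zuiddam did for the generic subrank, but with entropy in place of dimension and finite differences in place of the differential. Its core is an asymptotic formula for the entropy of a sum of random powers.
\end{abstract}

\tableofcontents

\section{Introduction}

We determine how many random errors are corrected by a Reed--Muller code whose parity checks have constant degree. The syndrome of such a code is a symmetric tensor over $\F_2$, and decoding means finding its shortest decomposition. Counting parameters bounds the number of summands that can be recovered. Whether this bound is attained is the high-rate capacity problem of Abbe, Shpilka and Wigderson \cite{ASW}; see also the survey \cite{ASY}. For every fixed degree $d\ge3$ of the checks, we:
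\begin{itemize}
\item show that the bound is attained, so that these codes achieve capacity on the binary symmetric channel with vanishing block error probability,
\item compute the entropy of the syndrome of any number of random errors, up to lower-order terms,
\item deduce the typical coset weight and a new upper bound on the covering radius.
\end{itemize}

\subsection{Syndromes and capacity}

Throughout, $d\ge3$ is fixed, $e=d-1$, $V=\F_2^n$ and $n\to\infty$. Logarithms and entropies are in base two. Let $P_i$ be the space of functions $V\to\F_2$ of degree at most $i$, and let $N_i=N_i(n)=\sum_{j\le i}\binom nj$ be its dimension. Let $v_i(x)\in P_i^*$ be evaluation at $x$. In coordinates, $v_i(x)$ lists the entries of $(1,x)^{\otimes i}$.

\paragraph{Syndromes.}
The \emph{syndrome} of a set or tuple $X$ of points of $V$ is
\[
S(X)=\sum_{x\in X}v_d(x)\in P_d^*.
\]
The code $\RM(n-d-1,n)$ consists of the indicator vectors of the sets with syndrome zero. Its length is $2^n$ and its rate is $1-N_d/2^n$. A \emph{decoder} is a map from syndromes to sets. A \emph{rival} of $E\subseteq V$ is a set $E'\ne E$ with $S(E')=S(E)$ and $|E'|\le|E|$. Minimum-distance decoding corrects every error set that has no rival. The \emph{weight} $\wt(T)$ of $T\in P_d^*$ is the least size of a set with syndrome $T$, and the \emph{covering radius} is the largest weight.

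\paragraph{Capacity.}
The binary symmetric channel flips each bit independently with probability $p\le1/2$. Let $H_2$ be the binary entropy function. As in \cite{ASW}, codes whose rate tends to one \emph{achieve capacity} if, for each $\varepsilon>0$, they can be decoded with probability $1-o(1)$ whenever $H_2(p)\le(1-\varepsilon)(1-\text{rate})$.

\subsection{Our Results}

\paragraph{(1) The number of correctable errors.}
The upper bound is the usual count.

\begin{proposition}\label{prop:upper}
Let $\varepsilon>0$ and $(1+\varepsilon)n^{d-1}/d!\le r\le2^{n-1}$. Every decoder recovers a uniformly random $r$-subset of $V$ with probability $o(1)$.
\end{proposition}

Our main theorem matches it.

\begin{theorem}\label{thm:main}
Let $d\ge3$, $\varepsilon>0$ and $r\le(1-\varepsilon)n^{d-1}/d!$. A uniformly random $r$-subset of $V$ has no rival with probability $1-2^{-\Omega(n)}$.
\end{theorem}

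\begin{corollary}\label{cor:capacity}
For every fixed $d\ge3$, the codes $\RM(n-d-1,n)$ achieve capacity on the binary symmetric channel.
\end{corollary}

The guarantee in \cite{ASW} has order $n^{\lfloor(d-1)/2\rfloor}$. For $\RM(n-4,n)$, for instance, we raise the number of errors from about $n$ to about $n^2/6$. The hypothesis $d\ge3$ is needed. When $d=2$, any four affinely independent points have the same syndrome as the other four points of their affine span.

\paragraph{(2) Coset weights and covering radius.}

\begin{theorem}\label{thm:cover}
Let $d\ge3$. All but a fraction $o(1)$ of the syndromes have weight $(1+o(1))n^{d-1}/d!$. The covering radius of $\RM(n-d-1,n)$ is at most $(2+o(1))n^{d-1}/d!$.
\end{theorem}

The bounds of Cohen and Litsyn \cite{CL} place the covering radius between $1-o(1)$ and $d+o(1)$ times $n^{d-1}/d!$.

\paragraph{(3) Technical result: entropy of sums of random powers.}
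Let $x_1,x_2,\dots$ be independent uniform points of $V$, and put $S_r=S(x_1,\dots,x_r)$. This is an $N_d$-bit function of $rn$ random bits. Both theorems above follow from the fact that its entropy is nearly as large as these two numbers permit.

\begin{theorem}\label{thm:entropy}
For $d\ge3$ we have $H(S_r)=\min(rn,N_d)-o(n^d)$, uniformly in $r$.
\end{theorem}

\subsection{Technical Overview}

\paragraph{The parameter count.}
Derksen, Makam and Zuiddam \cite{DMZ} bound the generic subrank by counting the parameters of a polynomial map into tensor space. They show that the count is essentially tight by differentiating one tensor leg at a time. Each leg contributes a space of slices tensored with that leg, and in order at least three these structured subspaces fill tensor space without waste.

For the map $X\mapsto S(X)$, similar subspaces occur. Write $\partial_uQ(x)=Q(x+u)+Q(x)$. Replacing each $x_i$ by $x_i+c_iu$, with $c_i\in\F_2$, changes the syndrome by
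\[
Q\longmapsto\sum_ic_i\,\partial_uQ(x_i).
\]
This is the product of $u$ with the \emph{slice} $\sum_ic_iv_e(x_i)$. The difficulty is that the rank of a differential does not control the size of an image over $\F_2$. We therefore cannot use the theorems of \cite{DMZ}, and we measure the contribution of the slices by their entropy.

\paragraph{The entropy formula.}
Adding a variable appends a random slice to the syndrome. We prove a dichotomy: either the slice has nearly full entropy given the syndrome, or the syndrome already nearly determines the points.

Suppose that the slice is deficient. The polynomial Freiman--Ruzsa theorem gives a large space of polynomials whose sum over a block of points can be predicted from the syndrome. This space hardly changes when some points are removed, so it is close to a space that is independent of those points. Finite differences then show that $\Omega(n)$ linear forms can be predicted on those points. A space of linear forms takes only $n^2$ bits to specify. This allows us to apply the symmetry under $\GL(V)$ and predict all linear forms.

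\paragraph{Exact recovery.}
The entropy formula puts a typical error position in a list of size $2^{o(n)}$. We average such lists over all quotients of $V$ of a fixed dimension. Fourier analysis shows that the only points to survive are sums of very few, or of nearly all, error positions. We tell the true positions apart from the other sums by adding known points to the syndrome.

\subsection{Related Work}

At constant rate, Reed--Muller codes achieve capacity for erasures by Kudekar et al.\ \cite{KKM}. For errors this was proved by Reeves and Pfister \cite{RP} for bit error and by Abbe and Sandon \cite{AS} for block error. These theorems do not cover redundancy polylogarithmic in the length. In that range, \cite{ASW} shows that checks of degree $2j+1$ correct $(1-o(1))N_j$ random errors. Efficient decoders for this number of errors were given in \cite{SSV,KP}, and Kopparty and Potukuchi \cite{KP} made the connection with tensor decomposition explicit. We know of no earlier result that reaches even the order $n^{d-1}$.

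Over $\mathbb C$, the counterparts of Theorems~\ref{thm:entropy} and~\ref{thm:main} are the Alexander--Hirschowitz theorem \cite{AH} and generic identifiability \cite{COV}. Buczy\'nski and Micha\l ek \cite{BM} recently showed that the maximal rank of $n\times n\times n$ tensors is asymptotic to the parameter count, over the reals and over algebraically closed fields. These results do not apply over a fixed finite field.

Several of our tools have earlier sources. Locating a threshold by symmetry and conservation of entropy is the strategy of \cite{KKM}, and combining many subspaces to improve a decoder is central to \cite{AS}. The entropic Freiman--Ruzsa theorem of \cite{GGMT} was applied to Reed--Muller codes of constant rate in \cite{ASSV}. Revealing variables to reduce correlations is the pinning method \cite{Mon}. Our stability step is modelled on the stationarity lemma for secant varieties \cite{BC}. Grading Fourier coefficients by matrix rank is standard (see \cite{EKL}), and Lemma~\ref{lem:coupling} is a form of the leftover hash lemma \cite{ILL}.

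\subsection{Paper Organization}

Section~\ref{sec:upper} gives the counting bound. Section~\ref{sec:lower} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:entropy}, which is proved in Section~\ref{sec:entropy}. Section~\ref{sec:cover} treats the covering radius, and Section~\ref{sec:open} lists open problems.

\section{Upper bound on the number of correctable errors}\label{sec:upper}

From now on $M=n^e$ and $N=N_e$. For $n\ge2$ we have $N\le M$. Also $N_d=(1+o(1))nM/d!$.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
A decoder is correct on at most $2^{N_d}$ sets. With $r_0=\lceil(1+\varepsilon)M/d!\rceil$, the number of $r$-subsets is at least $\binom{2^n}{r_0}\ge(2^n/r_0)^{r_0}=2^{(1+\varepsilon-o(1))N_d}$.
\end{proof}

\section{Lower bound on the number of correctable errors}\label{sec:lower}

Write $X_A=(x_i)_{i\in A}$ and $h_t=H(x_1\mid S_t)$. For $B\subseteq[t]$, knowing $(S_t,X_B)$ is the same as knowing $X_B$ and the syndrome of the other $t-|B|$ points, which are independent of $X_B$. We refer to conditioning on $X_B$ as \emph{pinning} $B$. It follows that $h_t$ is nondecreasing and that, for disjoint $A,B\subseteq[t]$,
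\begin{equation}\label{eq:pin}
H(X_A\mid S_t,X_B)=\sum_{i=0}^{|A|-1}h_{t-|B|-i},
\qquad
tn-H(S_t)=\sum_{i=1}^th_i.
\end{equation}

\begin{lemma}\label{lem:small-h}
For fixed $\varepsilon>0$ and $t\le(1-\varepsilon)M/d!$ we have $h_t=o(n)$.
\end{lemma}

\begin{proof}
Let $t^*=\lfloor N_d/n\rfloor$. By \eqref{eq:pin} and Theorem~\ref{thm:entropy}, $(t^*-t)h_t\le t^*n-H(S_{t^*})=o(nM)$.
\end{proof}

\subsection{A test for error positions}

Fix $0<\varepsilon<1$ and let $r=\lfloor(1-\varepsilon)M/d!\rfloor$. Put $k=\lfloor\gamma n\rfloor$, $\bar n=n-k$ and $\bar V=\F_2^{\bar n}$. Here $0<\gamma\le1/2$ is a constant so small that $r+2n\le(1-\varepsilon/2)\bar n^e/d!$ for large $n$.

Let $\Lambda=2^{\gamma n/100}$, and let $\ell$ be the least integer with $\binom r\ell\ge\Lambda^5$. Then $\ell\le n$ and $\ell\to\infty$. Put $\rho=1/(4\ell)$. For $a\in\F_2^r$ of Hamming weight $|a|$, write $x_a=\sum_ia_ix_i$. The set
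\[
\cA=\{a\in\F_2^r:\min(|a|,r-|a|)<\ell\}
\]
has size at most $2\ell\Lambda^5\le\Lambda^6$.

\begin{lemma}\label{lem:test}
There are a function $g:\bar V^r\times\bar V\to[0,1]$ and a number $\beta^*\ge1/4$ such that:
\begin{enumerate}
\item $g(X,y)$ depends only on $(S(X),y)$ and is invariant under $\GL(\bar V)$;
\item $\sum_yg(X,y)\le\Lambda$ for every $X$;
\item the numbers $\beta_a=\E_X\,g(X,x_a)$ satisfy $\beta_a=\beta^*$ if $|a|=1$, and $\beta_a\le\beta^*-\rho$ if $|a|\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\bar V$ with $t=r+2\ell$ points. Let $Y(S)$ be the set of $y$ with $\Pr(x_1=y\mid S_t=S)\ge1/\Lambda$. This list has at most $\Lambda$ elements and is equivariant under $\GL(\bar V)$. Put
\[
p(m)=\Pr\bigl(x_1+\dots+x_m\in Y(S_t)\bigr).
\]
Lemma~\ref{lem:small-h} and Markov's inequality give $p(1)\ge1/2$.

Suppose $\ell\le m\le t-\ell$. By symmetry we may compute $p(m)$ with the sum over a random $m$-subset of $[t]$. The sums over two independent such subsets agree with probability at most $\binom tm^{-1}+2^{-\bar n}$. So Cauchy--Schwarz gives $p(m)^2\le\Lambda(\Lambda^{-5}+2^{-\bar n})=o(1)$.

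Choose $m^*\in[\ell]$ maximizing $p(m)+\rho m$, and put $\beta^*=p(m^*)$. Then $\beta^*\ge1/4$, and $p(m)\le\beta^*-\rho$ for all $m^*<m\le t-\ell$. With $z_1,\dots,z_{2\ell}$ independent and uniform in $\bar V$, define
\[
g(X,y)=\Pr_z\bigl(y+z_1+\dots+z_{m^*-1}\in Y(S(X)+S(z_1,\dots,z_{2\ell}))\bigr).
\]
The first two properties are inherited from $Y$. The third holds because $\beta_a=p(|a|+m^*-1)$ and $|a|+m^*-1\le t-\ell$.
\end{proof}

\subsection{Averaging over quotients}

For $X\in V^r$ and $y\in V$ let $G(X,y)=\E_\pi\,g(\pi X,\pi y)$, where $\pi:V\to\bar V$ is a uniformly random linear surjection. Since $S(X)$ determines $S(\pi X)$, the value $G(X,y)$ depends only on $(S(X),y)$.

\begin{lemma}\label{lem:average}
With probability $1-2^{-\Omega(n)}$ over uniform $X\in V^r$, every $y\in V$ satisfies
\[
\Bigl|G(X,y)-\sum_{a\in\cA}\beta_a\one[y=x_a]\Bigr|\le\rho/4.
\]
\end{lemma}

\begin{proof}
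View $(X,y)$ as a matrix with $r+1$ rows. The characters are indexed by matrices of the same shape. Write $G=G_0+G_1+G_2$ for the parts of the Fourier expansion with index of rank $0$, rank $1$ and rank at least $2$. Composition with $\pi$ preserves the rank of a character.

Call a function of $(X,y)$ \emph{negligible} if, with probability $1-2^{-\Omega(n)}$ over $X$, its largest absolute value over $y$ is $2^{-\Omega(n)}$. Since $\rho\ge1/(4n)$, it suffices to show that the difference in the lemma is negligible. The constant $G_0=\E g\le\Lambda2^{-\bar n}$ is negligible.

\emph{Rank at least two.} A given character of rank $j$ factors through $\pi$ with probability at most $2^{-kj}$. Cauchy--Schwarz and Parseval give $\E G_2^2\le2^{-2k}\E g^2\le2^{-2k}\Lambda2^{-\bar n}$. Hence $\E_X\sum_yG_2^2\le\Lambda2^{-k}$, and $G_2$ is negligible.

\emph{Rank one.} For $c\in\F_2^{r+1}$ put
\[
\varphi(c)=(2^{\bar n}-1)\bigl(\E[g\mid\text{the first column is }c]-\E g\bigr).
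\]
Both expectations lie in $[0,\Lambda2^{1-\bar n}]$, so $|\varphi|\le2\Lambda$. Also $\E\varphi=0$. By invariance, the coefficient $\hat g(\alpha\otimes b)$ is the same for all nonzero $b\in\bar V^*$. Therefore $\hat\varphi(\alpha)=\sum_{b\ne0}\hat g(\alpha\otimes b)$ for $\alpha\neq0$. It follows that
\[
\hat\varphi(a,1)=\beta_a-\E g,
\qquad
G_1(X,y)=\E_{b\in V^*\setminus0}\ \varphi(b(X),b(y)),
\]
where $b(X)=(b(x_i))_{i\le r}$. We split the Fourier expansion of $\varphi$ into three parts and consider their contributions to $G_1$.

The frequencies $(a,0)$ contribute a function of $X$ alone. The vectors $b(X)$ are uniform and pairwise independent, so this function has mean square at most $4\Lambda^2/(2^n-1)$. It is negligible.

The frequencies $(a,1)$ with $a\in\cA$ contribute
\[
\sum_{a\in\cA}(\beta_a-\E g)\Bigl(\one[y=x_a]-\frac{\one[y\ne x_a]}{2^n-1}\Bigr).
\]
This differs from $\sum_{a\in\cA}\beta_a\one[y=x_a]$ by $O(\Lambda^72^{-\bar n})$.

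The remaining frequencies contribute
\[
G'(X,y)=\E_{b\ne0}(-1)^{b(y)}f(b(X)),
\qquad
f(c)=\sum_{a\notin\cA}(\beta_a-\E g)(-1)^{a\cdot c}.
\]
We have $|f|\le2\Lambda+|\cA|\le3\Lambda^6$ and $\sum_a\hat f(a)^2\le4\Lambda^2$. As $\hat f(a)$ depends only on $|a|$, each nonzero coefficient occurs at least $\Lambda^5$ times. So $\hat f(a)^2\le4\Lambda^{-3}$ and $\sum_a\hat f(a)^4\le16/\Lambda$. Now
\[
\sum_yG'(X,y)^4=\frac{2^n}{(2^n-1)^4}\sum_{\substack{b_1+b_2+b_3+b_4=0\\ b_i\ne0}}\ \prod_{i=1}^4f(b_i(X)).
\]
If $b_1,b_2,b_3$ are linearly independent, the product has expectation $\sum_a\hat f(a)^4$. Otherwise the $b_i$ are equal in pairs, which happens for at most $3\cdot2^{2n}$ quadruples. Thus $\E_X\sum_yG'^4\le32/\Lambda+O(\Lambda^{24}2^{-n})$, and $G'$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $E_0\subseteq E$ has a rival $E_0'$, then $(E\setminus E_0)\mathbin{\triangle}E_0'$ is a rival of $E$. So it is enough to treat the value of $r$ fixed above.

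Let the decoder output $\{y\ne0:G(X,y)\ge\beta^*-\rho/2\}$. The points $x_a$ with $a\in\cA$ are distinct except with probability $\Lambda^{12}2^{-n}$, and in that case the $x_i$ are distinct and nonzero. Call $X$ \emph{decoded} if its points are distinct and the output is $\{x_1,\dots,x_r\}$. By Lemmas~\ref{lem:test} and~\ref{lem:average}, $X$ is decoded with probability $1-2^{-\Omega(n)}$.

Each syndrome belongs to at most $r!$ decoded tuples. Suppose that the set underlying these tuples has a rival $E'$. The syndrome determines the parity of a set, so $|E'|=r-2i$ for some $i\ge0$. Adjoin to $E'$ any $i$ further points, each taken twice. This gives at least $\binom{2^n-r}{i}r!/2^i\ge r!$ tuples that have the same syndrome and are not decoded. Hence the decoded tuples with a rival are no more numerous than the tuples that are not decoded. Conditioning on the points being distinct finishes the proof.
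\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:capacity}]
Suppose $2^nH_2(p)\le(1-\varepsilon)N_d$. The function $H_2$ is increasing on $[0,1/2]$ and $H_2(p)\ge p\log(1/p)$, so $p2^n\le(1-3\varepsilon/4)M/d!$ for large $n$. By the Chernoff bound there are at most $(1-\varepsilon/2)M/d!$ errors, except with probability $2^{-\Omega(M)}$. Given its size, the error set is uniform, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Entropy of sums of random powers}\label{sec:entropy}

\subsection{Adding one variable at a time}

Write $\cH(r,n)=H(S_r)$ to show the number of variables. Give the points a new coordinate, with independent uniform values $c_1,\dots,c_r$. The new syndrome consists of $S_r$ and the slice $\sigma=\sum_{i\le r}c_iv_e(x_i)$. Hence
\[
\cH(r,n+1)-\cH(r,n)=H(\sigma\mid S_r)\le N_e(n)=N_d(n+1)-N_d(n).
\]

\begin{proposition}[Dichotomy]\label{prop:dichotomy}
Fix $\varepsilon,R>0$. If $r\le RM$ and $H(\sigma\mid S_r)\le N-\varepsilon M$, then $\cH(r,n)=rn-o(n^d)$, uniformly in $r$.
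\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}, assuming Proposition~\ref{prop:dichotomy}]
The upper bound is clear. Since $\cH(r,n)$ is nondecreasing in $r$, we may assume $r\le M$. Fix $0<\gamma<1$. Call $j<n$ \emph{deficient} if $\cH(r,j+1)-\cH(r,j)\le N_e(j)-\gamma M$. If no $j$ is deficient, then summing gives $\cH(r,n)\ge N_d-1-\gamma n^d$.

Otherwise let $j$ be the largest deficient index. Then $N_e(j)\ge\gamma M$, so $j\ge\gamma^{1/e}n\ge\gamma n$ and $r\le j^e/\gamma$. The proposition, in $j$ variables, gives $\cH(r,j)\ge rj-\gamma^2n^d$ for large $n$. On the other hand $\cH(r,j)\le N_d(j)-1\le jN_e(j)$, so $N_e(j)\ge r-\gamma M$. Each index $i$ with $j<i<n$ therefore adds at least $N_e(i)-\gamma M\ge r-2\gamma M$ to the entropy. We obtain $\cH(r,n)\ge rn-r-3\gamma n^d$.
\end{proof}

The rest of the section proves the proposition. For an index set $A$ put $Z_A=\sum_{i\in A}v_e(x_i)$. For $Z\in P_e^*$ and a subspace $\cQ\subseteq P_e$, let $Z[\cQ]$ be the restriction of $Z$ to $\cQ$. For a space $L$ of linear forms, let $L(X_A)$ be the list of the values of these forms at the points of $X_A$.

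\subsection{General tools}

The first lemma takes the place of the computation of the differential.

\begin{lemma}[Finite differences]\label{lem:diff}
For every $\varepsilon>0$ there are $c,C>0$ such that the following holds for large $n$. Let $\cQ\subseteq P_e$ have dimension at least $\varepsilon M$, and let $s\ge1$. There is a subspace $L\subseteq V^*$ of dimension at least $cn$ such that, for $|A|=s$,
\[
H\bigl(L(X_A)\mid Z_A[\cQ]\bigr)\le Cs^{1+1/(e-1)}.
\]
\end{lemma}

\begin{proof}
Let $q=\lceil s^{1/(e-1)}\rceil$ and identify $A$ with a subset of $[q]^{e-1}$. Write $X=X_A$. For $0\le i\le e-1$ and a space $\cP$ of polynomials, let $\Phi_i(\cP,X)$ be the list of the sums
\[
\sum_{t\in A:\ (t_1,\dots,t_i)=a}Q(x_t)\qquad(Q\in\cP,\ a\in[q]^i).
\]
Thus $\Phi_0(\cQ,X)=Z_A[\cQ]$, while $\Phi_{e-1}$ lists values at individual points.

Let $f=e-i\ge2$, and let $\cP\subseteq P_f$ have dimension at least $\varepsilon'n^f$ for a constant $\varepsilon'>0$. We claim that there is $\cP'\subseteq P_{f-1}$ of dimension at least $\varepsilon'n^{f-1}/2$ with
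\begin{equation}\label{eq:step}
H\bigl(\Phi_{i+1}(\cP',X)\mid\Phi_i(\cP,X)\bigr)\le3qs/\varepsilon'.
\end{equation}
Let $u_1,\dots,u_n$ be the standard basis of $V$. Let $\cP_j$ consist of the members of $\cP$ that do not depend on the first $j$ variables. Put
\[
a_j=\dim\partial_{u_j}\cP_{j-1}=\dim\cP_{j-1}-\dim\cP_j,
\qquad
b_j=H\bigl(\Phi_i(\cP_{j-1},X)\mid\Phi_i(\cP_j,X)\bigr).
\]
Then $a_j\le n^{f-1}$ and $\sum_ja_j\ge\varepsilon'n^f-1$. So at least $\varepsilon'n/3$ indices have $a_j\ge\varepsilon'n^{f-1}/2$. Since $\sum_jb_j\le sn$, one of them has $b_j\le3s/\varepsilon'$. For this $j$ take $\cP'=\partial_{u_j}\cP_{j-1}$.

For $m\in[q]$, let $X^m$ arise from $X$ by adding $u_j$ to each $x_t$ with $t_{i+1}=m$. The tuple $X^m$ is uniform, and $\Phi_i(\cP_j,X^m)=\Phi_i(\cP_j,X)$. Hence $H(\Phi_i(\cP_{j-1},X^m)\mid\Phi_i(\cP,X))\le b_j$. The $q$ differences $\Phi_i(\cP_{j-1},X^m)-\Phi_i(\cP_{j-1},X)$ together make up $\Phi_{i+1}(\cP',X)$. This proves \eqref{eq:step}.

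Apply the claim $e-1$ times, starting from $\cQ$, and let $L$ consist of the linear parts of the resulting affine functions.
\end{proof}

Next, for $F\subseteq\F_2^m$ and a degree bound $D$, call $\{y\in F:p(y)=1\}$ a \emph{support in $F$} if $\deg p\le D$. Let $F^{(b)}$ be the union of the supports in $F$ that have at most $b$ elements.

\begin{lemma}[Small supports]\label{lem:supports}
We have $|F^{(b)}|\le b\Delta$, where $\Delta=\sum_{j\le D}\binom mj$.
\end{lemma}

\begin{proof}
The indicator functions of these supports span a space of dimension at most $\Delta$. Choose a basis among them. The supports of the basis functions cover $F^{(b)}$.
\end{proof}

The last two lemmas compare a tuple of nearly full entropy with a uniform tuple.

\begin{lemma}[Coupling]\label{lem:coupling}
Let $\tilde X\in V^t$ be random with $H(\tilde X)\ge tn-D$, and let $1\le k\le n$. There are a $k$-dimensional subspace $K\subseteq V$ and a coupling of $\tilde X$ with a uniform $X\in V^t$ such that
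\[
\E\,\#\{i:\tilde x_i-x_i\notin K\}\le2(D+t)/k+t2^{-k/4}.
\]
\end{lemma}

\begin{proof}
Let $p$ be a distribution on $V$. Under $p$, the variable $\log(2^np(x))$ has mean $n-H(p)$, and its negative part has mean at most one. So the points with $p(x)>2^{k/2-n}$ have total mass at most $2(n-H(p)+1)/k$.

Let $p'$ be the restriction of $p$ to the other points, and put $\hat p'(b)=\sum_xp'(x)(-1)^{b(x)}$. Then $\sum_b\hat p'(b)^2\le2^{k/2}$. The squared $\ell_1$-distance between the image of $p'$ on $V/K$ and the uniform measure of the same mass is at most $\sum_{b\in K^\perp\setminus0}\hat p'(b)^2$. For uniformly random $K$, this has mean at most $2^{-k/2}$. So on average over $K$, the image of $p$ on $V/K$ is within total variation distance $2(n-H(p)+1)/k+2^{-k/4}$ of uniform.

Apply this to the law of $\tilde x_i$ given $\tilde x_1,\dots,\tilde x_{i-1}$. The expected values of $n-H(p)$ sum to at most $D$. Fix $K$ for which the expected distances have sum at most the claimed bound. Now generate the pairs $(\tilde x_i,x_i)$ in order. At each step, couple $\tilde x_i+K$ optimally with a uniform coset, and choose $x_i$ uniformly in that coset.
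\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $t=O(M)$, and let $\tilde X\in V^t$ have entropy $tn-O(M)$. Let $X\in V^t$ be uniform. For any fixed $L\subseteq V^*$ and $B\subseteq[t]$,
\[
H\bigl(L(X_B)\mid S(X)\bigr)=H\bigl(L(\tilde X_B)\mid S(\tilde X)\bigr)+O(M\sqrt n).
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:coupling} with $k=\lceil\sqrt n\rceil$. In expectation there are $O(M/\sqrt n)$ exceptional indices, meaning those with $\tilde x_i-x_i\notin K$. Record the following data:
\begin{itemize}
\item the set of exceptional indices, and both points at each of them;
\item the differences $\tilde x_i-x_i\in K$ at the other indices;
\item the sum of $v_d(\tilde x_i)-v_d(x_i)$ over the other indices.
\end{itemize}
The last item annihilates all polynomials on $V/K$, so it lies in a fixed space of dimension $N_d(n)-N_d(n-k)\le kN$. The whole record thus has entropy $O(M\sqrt n)$. It determines $S(\tilde X)-S(X)$ and $L(\tilde X_B)-L(X_B)$. So the entropy of the syndrome, and its joint entropy with the values of $L$ on $B$, each change by $O(M\sqrt n)$ in passing from $\tilde X$ to $X$.
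\end{proof}

\subsection{From a deficient slice to predictable polynomials}

Assume the hypotheses of Proposition~\ref{prop:dichotomy}. Fix $0<\eta<1$ and put $w=\lfloor\eta M\rfloor$. We will prove that, for large $n$,
\begin{equation}\label{eq:goal}
h_{r-6w}\le\eta n\qquad\text{if }r\ge7w.
\end{equation}
By \eqref{eq:pin} this gives $rn-H(S_r)\le(R+7)\eta n^d$, an inequality that is trivial when $r<7w$. So \eqref{eq:goal} implies the proposition. From now on $r\ge7w$.

For $s\le t$ let $\psi(s,t)=H(Z_{[s]}\mid S_t)$. By pinning, $\psi$ is nondecreasing in $t$.

\begin{lemma}\label{lem:block}
If $s=O(n^{e-1})$ and $s\le t\le r-4w$, then $\psi(s,t)\le N-\varepsilon M+o(M)$.
\end{lemma}

\begin{proof}
Put $r_1=r-4w$ and $\sigma_1=\sum_{i\le r_1}c_iv_e(x_i)$. For $t\ge r_1+s$ and $A=\{t-s+1,\dots,t\}$ we have
\[
I(X_A;\sigma_1\mid S_t)=H(\sigma_1\mid S_t)-H(\sigma_1\mid S_{t-s}).
\]
These entropies lie in $[0,N]$. So for some $t\in[r_1+s,r_1+w]$ the mutual information is at most $N/\lfloor w/s\rfloor=o(M)$. By monotonicity it suffices to bound $\psi(s,t)$ for this $t$.

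With probability $1-o(1)$, the last $4w$ bits $c_i$ include at least $w$ zeros and $w$ ones. Condition on these bits. Pin all of the last $4w$ points except for $s$ with $c_i=1$ and $t-r_1-s$ with $c_i=0$. This shows that
\[
H(\sigma\mid S_r)\ge(1-o(1))H(\sigma_1+Z_A\mid S_t).
\]
Finally, $H(\sigma_1+Z_A\mid S_t)\ge H(Z_A\mid S_t,\sigma_1)\ge\psi(s,t)-o(M)$.
\end{proof}

We need two published results. For random variables $Y,Y'$ in a finite vector space over $\F_2$, their Ruzsa distance is $\dist(Y,Y')=H(Y_1+Y_2)-\frac12H(Y)-\frac12H(Y')$, where $Y_1,Y_2$ are independent copies of $Y,Y'$. Let $U_W$ be uniform on a subspace $W$.

\begin{theorem}[{\cite[Theorem 1.8 and Lemma A.2]{GGMT}}]\label{thm:pfr}
Let $Y,Y'$ be as above.
\begin{enumerate}
\item (Freiman--Ruzsa.) There is a subspace $W$ with $\dist(Y,U_W)\le11\dist(Y,Y')$.
\item (Balog--Szemer\'edi--Gowers.) For any joint law of $(Y,Y')$, with $Z=Y+Y'$,
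\[
\E_{z\sim Z}\dist\bigl((Y\mid Z=z),(Y'\mid Z=z)\bigr)\le3I(Y;Y')+2H(Z)-H(Y)-H(Y').
\]
\end{enumerate}
\end{theorem}

We have $\dist(Y,U_W)=H(Y\bmod W)+\frac12(\dim W-H(Y))$ and $H(Y)\le H(Y\bmod W)+\dim W$. Consequently
\begin{equation}\label{eq:dist}
H(Y\bmod W)\le2\dist(Y,U_W),\qquad\dim W\le H(Y)+2\dist(Y,U_W).
\end{equation}

Fix a block size $s$ with $1\le s=O(n^{e-1})$. For $\lambda>0$ and $t\ge s$ define
\[
\Psi_\lambda(t)=\E_{S\sim S_t}\max_{\cQ\subseteq P_e}\Bigl(\dim\cQ-\lambda H\bigl(Z_{[s]}[\cQ]\mid S_t=S\bigr)\Bigr)\in[0,N].
\]
This is large when the sums of many polynomials over a block can be predicted from $S_t$. Suppose that $A,B\subseteq[t]$ are disjoint, that $|A|=s$, and that $\cQ$ is a function of $(S_t,X_B)$. Pinning gives
\begin{equation}\label{eq:trial}
\Psi_\lambda(t-|B|)\ge\E\dim\cQ-\lambda H\bigl(Z_A[\cQ]\mid S_t,X_B\bigr).
\end{equation}
In particular $\Psi_\lambda(t)$ is nonincreasing in $t$, as well as in $\lambda$.

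\begin{lemma}\label{lem:potential}
For each fixed $\lambda$ and large $n$, we have $\Psi_\lambda(t)\ge\varepsilon M/2$ whenever $s\le t\le r-5w$.
\end{lemma}

\begin{proof}
Let $J$ be a large constant, and put $\theta=3M/J$ and $T=3\cdot2^Js$. By pigeonhole there is $t\in[r-5w+T,r-4w]$ with $h_t-h_{t-T}\le n/\lfloor w/T\rfloor=O(1)$. By \eqref{eq:pin}, any disjoint $A,B\subseteq[t]$ with $|A|+|B|\le T$ satisfy
\begin{equation}\label{eq:indep}
I(X_A;X_B\mid S_t)=O(T)=o(M).
\end{equation}
Again by pigeonhole, some $s'=2^js$ with $0\le j<J$ has $\psi(2s',t)-\psi(s',t)\le M/J$.

Take disjoint $A',B,C\subseteq[t]$ of size $s'$, and let $\Gamma=(S_t,Z_B+Z_C)$. Apply Theorem~\ref{thm:pfr}(2) conditionally on $S_t$. By \eqref{eq:indep}, the mean distance between the laws of $Z_B$ and $Z_C$ given $\Gamma$ is at most $\theta$. Apply Theorem~\ref{thm:pfr}(1) for each value of $\Gamma$, and let $\cQ=W^\perp$. Then \eqref{eq:dist} and Lemma~\ref{lem:block} give
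\begin{equation}\label{eq:W}
H(Z_B[\cQ]\mid\Gamma)\le22\theta,
\qquad
\E\dim\cQ\ge N-\psi(s',t)-22\theta\ge\varepsilon M-23\theta.
\end{equation}

We show that the same $\cQ$ works for $A'$. By \eqref{eq:indep},
\begin{align*}
H(Z_B\mid\Gamma,Z_{A'})&=H(Z_B,Z_C\mid S_t,Z_{A'})-H(Z_B+Z_C\mid S_t,Z_{A'})\\
&\ge2\psi(s',t)-\psi(2s',t)-o(M).
\end{align*}
Also $H(Z_{A'}+Z_B\mid\Gamma)\le\psi(2s',t)$. Subtracting gives $I(Z_{A'};Z_{A'}+Z_B\mid\Gamma)\le\theta$. By restricting both variables to $\cQ$, we see that this mutual information is at least $H(Z_{A'}[\cQ]\mid\Gamma)-H(Z_B[\cQ]\mid\Gamma)$. So $H(Z_{A'}[\cQ]\mid\Gamma)\le23\theta$.

Choose $A\subseteq A'$ of size $s$ and pin $B\cup C\cup(A'\setminus A)$. By \eqref{eq:trial} and \eqref{eq:W},
\[
\Psi_\lambda(r-5w)\ge\Psi_\lambda(t-3s'+s)\ge\varepsilon M-23(1+\lambda)\theta.
\]
This is at least $\varepsilon M/2$ when $J$ is large enough.
\end{proof}

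\subsection{From predictable polynomials to predictable points}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
It remains to prove \eqref{eq:goal}. Let $c,C$ be the constants of Lemma~\ref{lem:diff} for $\varepsilon/4$, and put $\beta=\eta/(9\lceil1/c\rceil)$. Set
\[
s=\lfloor\delta n^{e-1}\rfloor,\qquad m=sn,\qquad b=\beta m.
\]
We choose a small constant $\delta>0$ and then a large constant $\lambda_0$ so that, for large $n$,
\begin{equation}\label{eq:constants}
\frac{N}{\lambda_0b}+\frac{Cs^{1+1/(e-1)}}{b}+2^{-b}\le\frac{\beta\varepsilon}{16}.
\end{equation}
Next choose a constant $\beta'>0$ so that $\Delta=\sum_{j\le e\beta'm}\binom mj\le2^b$. Finally choose a constant integer $J$ with $2N/(J\beta'm)\le\varepsilon/16$, and put $a=s\lfloor w/(Js)\rfloor=\Omega(M)$.

\medskip\noindent\emph{Step 1: the predictable space is stable.}
Consider the pairs $(\lambda,t)=(2^i\lambda_0,\,r-6w+ia)$ for $0\le i\le J$. By pigeonhole, one of them with $i\ge1$ satisfies
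\[
\Psi_{\lambda/2}(t-a)-\Psi_\lambda(t)\le N/J.
\]
Fix it. Let $\cQ$, a function of $S_t$, attain the maximum in $\Psi_\lambda(t)$. Let $\cQ'$, a function of $S_{t-a}$, attain the maximum in $\Psi_\lambda(t-a)$. Put $B=\{t-a+1,\dots,t\}$ and
\[
\kappa=\dim(\cQ+\cQ')-\dim(\cQ\cap\cQ').
\]
Then $\dim(\cQ+\cQ')=\frac12(\dim\cQ+\dim\cQ'+\kappa)$. Apply \eqref{eq:trial} to $\cQ+\cQ'$ and use subadditivity of entropy. This gives
\[
\Psi_{\lambda/2}(t-a)\ge\tfrac12\bigl(\E\kappa+\Psi_\lambda(t)+\Psi_\lambda(t-a)\bigr)\ge\tfrac12\E\kappa+\Psi_\lambda(t).
\]
Thus $\E\kappa\le2N/J$, and $\Pr(\kappa>\beta'm)\le\varepsilon/16$.

Lemma~\ref{lem:potential} gives $\E\dim\cQ'\ge\varepsilon M/2$. So the event $\mathcal E$ that $\dim\cQ'\ge\varepsilon M/4$ has probability at least $\varepsilon/4$. On $\mathcal E$, let $L$ be the space that Lemma~\ref{lem:diff} assigns to $\cQ'$ and $s$. Note that $\mathcal E$, $\cQ'$ and $L$ are independent of $X_B$.

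\medskip\noindent\emph{Step 2: most blocks are good.}
Partition $B$ into $a/s$ blocks of size $s$. For a block $A$, define three subsets of $V^A=\F_2^m$, each containing $X_A$:
\begin{itemize}
\item $F$ is the set of tuples with the same value of $Z_A[\cQ]$ as $X_A$;
\item $F'$ is the set of tuples with the same value of $Z_A[\cQ']$ as $X_A$;
\item $F_0$ is the set of tuples in $F'$ on which $L$ takes the values $L(X_A)$.
\end{itemize}
We use Lemma~\ref{lem:supports} with degree bound $e\beta'm$. On $\mathcal E$, call $A$ \emph{good} if
\begin{enumerate}
\item[(i)] the value of $Z_A[\cQ]$ has probability at least $2^{-b}$ given $S_t$,
\item[(ii)] $|F_0|\ge2^{-b}|F'|$, and
\item[(iii)] every support in $F_0$ that contains $X_A$ has more than $2^{-b}|F_0|/\Delta$ elements.
\end{enumerate}
Comparing $\cQ$ with the zero space shows that $H(Z_A[\cQ]\mid S_t)\le N/\lambda_0$. So (i) fails with probability at most $N/(\lambda_0b)$, by Markov's inequality.

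Given $S_{t-a}$, the tuple $X_A$ is uniform, and the mean of $\log(|F'|/|F_0|)$ is the entropy bounded in Lemma~\ref{lem:diff}. So (ii) fails with probability at most $Cs^{1+1/(e-1)}/b$. Given also $F_0$, the tuple is uniform on $F_0$. So (iii) fails with probability at most $2^{-b}$, by Lemma~\ref{lem:supports}.

By \eqref{eq:constants}, the probability that $\mathcal E$ holds and more than a fraction $\beta$ of the blocks are bad is at most $\varepsilon/16$. Let $\mathcal E^*$ be the event that $\mathcal E$ holds, $\kappa\le\beta'm$, and at most a fraction $\beta$ of the blocks are bad. Then $\Pr(\mathcal E^*)\ge\varepsilon/8$.

\medskip\noindent\emph{Step 3: a short list for $L(X_B)$.}
Assume $\mathcal E^*$ and let $A$ be good. Inside $F$, and also inside $F'$, the set $F\cap F'$ is cut out by at most $\kappa$ equations of degree at most $e$. Therefore $F\cap F'$ is a support in $F$, and $F\cap F_0$ is a support in $F_0$.

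Let $j=\lceil\log|F'|\rceil$. The first fact and Lemma~\ref{lem:supports} give
\[
F\cap F_0\subseteq F\cap F'\subseteq F^{(2^j)},\qquad|F^{(2^j)}|\le2|F'|\Delta.
\]
The second fact, with (ii) and (iii), gives $|F\cap F_0|\ge2^{-2b}|F'|/\Delta$. So $L$ takes the values $L(X_A)$ on at least a fraction $2^{-2b-1}\Delta^{-2}$ of $F^{(2^j)}$.

Given $S_t$, there are at most $2^b$ possibilities for $F$, by (i), and at most $m+1$ for $j$. Thus $L(X_A)$ belongs to a list that depends only on $(S_t,L)$ and has size at most
\[
(m+1)2^{3b+1}\Delta^2\le2^{6b}.
\]
There are at most $2^{a/s}$ choices for the set of bad blocks, and at most $2^{\beta an}$ for the points in them. So on $\mathcal E^*$, the value $L(X_B)$ belongs to a list of size at most $2^{8\beta an}$ that depends only on $(S_t,L)$.

\medskip\noindent\emph{Step 4: symmetry.}
The space $V^*$ has at most $2^{n^2}$ subspaces. Fix one of them, $L_0$, such that $\mathcal E^*\cap\{L=L_0\}$ has probability at least $2^{-n^2}\varepsilon/8$. Let $\tilde X$ be $X_{[t]}$ conditioned on this event. Then $H(\tilde X)\ge tn-n^2-O(1)$, which is $tn-O(M)$ because $d\ge3$. By Step~3, $H(L_0(\tilde X_B)\mid S(\tilde X))\le8\beta an$. Since $a=\Omega(M)$, Lemma~\ref{lem:transfer} gives
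\[
H\bigl(L_0(X_B)\mid S_t\bigr)\le9\beta an.
\]
Applying an element of $\GL(V)$ to all points preserves their law and acts bijectively on syndromes. So the same bound holds for every space of dimension $\dim L_0\ge cn$. Some $\lceil1/c\rceil$ such spaces span $V^*$. By \eqref{eq:pin},
\[
a\,h_{r-6w}\le H(X_B\mid S_t)\le9\lceil1/c\rceil\beta an=\eta an,
\]
which is \eqref{eq:goal}.
\end{proof}

\section{Application: Coset weights and covering radius}\label{sec:cover}

For $u_1,\dots,u_i\in V$ and $Q\in P_i$, the derivative $\partial_{u_1}\cdots\partial_{u_i}Q$ is a constant. It is multilinear in the $u_j$ and is a sum of $2^i$ values of $Q$. This defines a linear map $\omega_i:V^{\otimes i}\to P_i^*$ whose image is the annihilator of $P_{i-1}$. It sends a tensor of rank $q$ to a sum of at most $2^iq$ evaluations. Every tensor in $V^{\otimes i}$ has rank at most $n^{i-1}$. By induction on $i\ge1$, every element of $P_i^*$ is a sum of $O(n^{i-1})$ evaluations.

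\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $r=\lceil N_d/n\rceil$. For each fixed $\varepsilon>0$ there are $o(2^{N_d})$ sets of size at most $(1-\varepsilon)r$. This gives the lower bound on the typical weight.

By Theorem~\ref{thm:entropy}, $H(S_r)\ge N_d-\eta n^d$ for some $\eta=\eta(n)\to0$, and we may assume $\eta\ge n^{-1/2}$. Fix $T_0\in P_d^*$. Add to $S_r$ a sum of $O(n^{e-1})$ evaluations, chosen as a function of the restriction of $S_r$ to $P_e$, so that the result $S'$ agrees with $T_0$ on $P_e$. Then $\wt(S')\le r+o(M)$ and $H(S')\ge N_d-N-\eta n^d$.

The difference $S'-T_0$ lies in the image of $\omega_d$, which has dimension $N_d-N$. Let $\tilde X$ be a uniformly random preimage of it. Then $H(\tilde X)\ge n^d-\eta n^d$. Identify $V^{\otimes d}=V^{\otimes e}\otimes V$ with $V^M$, and apply Lemma~\ref{lem:coupling} with $k=\lceil\sqrt\eta\,n\rceil$. We obtain a uniform tensor $X$ such that $X-\tilde X$ is an element of $V^{\otimes e}\otimes K$ plus an expected number $O(\sqrt\eta\,M)$ of rank-one tensors.

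Every element of $V^{\otimes e}\otimes K$ has rank at most $kn^{e-1}=o(M)$. So $T=T_0+\omega_d(X)$ satisfies $\E\max(\wt(T)-r,0)=o(M)$. Moreover, $T$ is uniform among the syndromes that agree with $T_0$ on $P_e$. The estimate is uniform in $T_0$, so Markov's inequality proves the first assertion.

For the second we write an arbitrary element as a sum of two typical ones, as in \cite{BT} and \cite[Section 5]{DMZ}. More than half of all syndromes lie in a set $U$ on which the weight is at most $(1+o(1))r$. For every $T$, the sets $U$ and $T-U$ intersect. Hence $\wt(T)\le(2+o(1))r$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item Our proof needs $d$ to be fixed. Do the codes achieve capacity throughout the range between constant $d$ and constant rate?
\item Our decoder is not efficient. Can $\Omega(n^{d-1})$ random errors be corrected in time polynomial in the length $2^n$?
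\item Theorem~\ref{thm:cover} leaves a factor of two. Is the covering radius asymptotic to $n^{d-1}/d!$?
\item What is the true error term in Theorem~\ref{thm:entropy}? Below the threshold, the order of the points already accounts for a loss of about $\log r!$ bits.
\item Over a fixed finite field, is the rank of a typical $n\times n\times n$ tensor asymptotic to $n^2/3$?
\end{itemize}

\end{document}
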